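\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Restriction of toral eigenfunctions]{Restriction of toral eigenfunctions to hypersurfaces of non-vanishing curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bourgain and Rudnick conjectured that normalized eigenfunctions of the torus have uniformly bounded $L^2$ norms on a fixed hypersurface. We prove this bound, up to a factor $\lambda^\varepsilon$, for every smooth hypersurface with non-vanishing Gaussian curvature, in every dimension $d\geq3$ and on every flat torus. The principal curvatures may have mixed signs; in that case the known bound for $d\geq4$ was $\lambda^{1/4}$. As an application we obtain a trace inequality for orthonormal systems of Schr\"odinger waves.
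\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\mathbb T^d=\mathbb R^d/\Lambda$ be a flat torus, let $\Lambda^*$ be the dual lattice, and write $e(x)=e^{2\pi ix}$. An eigenfunction of frequency $\lambda$ is a sum $u=\sum a_me(m\cdot x)$ over $m\in\Lambda^*$ with $|m|=\lambda$. Given a hypersurface $\Sigma$, we ask for which $\rho$ one has
\begin{equation}\label{e:problem}
\|u\|_{L^2(\Sigma)}\leq C\lambda^\rho\|u\|_{L^2(\mathbb T^d)}.
\end{equation}
A single exponential shows that $\rho\geq0$ is necessary. We first review what is known about \eqref{e:problem}, and then the idea from the theory of Strichartz inequalities that we bring to it.

\subsection{Restriction of eigenfunctions to hypersurfaces}
On any compact manifold, the analogue of \eqref{e:problem} holds with $\rho=\frac14$, and with $\rho=\frac16$ if the second fundamental form of $\Sigma$ is definite; see Tataru \cite{Tataru}, Burq--G\'erard--Tzvetkov \cite{BGT-restriction} and Hu \cite{Hu}. Much more is expected on the torus.

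\begin{theorem}[\cite{BR-note,BR}]
Let $d=2,3$ and $\Lambda=\mathbb Z^d$. If $\Sigma$ is real analytic with non-vanishing curvature, then \eqref{e:problem} holds with $\rho=0$, and the reverse inequality holds for large $\lambda$.
\end{theorem}

Bourgain and Rudnick conjectured that this remains true in all dimensions, and that the upper bound holds for all real analytic hypersurfaces \cite[Conjecture 1.9]{BR}. For $d\geq4$ there are several partial results. Hezari--Rivi\`ere \cite{HR} treated density one subsequences of eigenfunctions. Huang--Zhang \cite{HZ} proved the upper bound for rational hyperplanes, and Zhang--Zhu \cite{ZZ} obtained $\rho>\frac18$ for all hyperplanes. Very recently Demeter \cite{Demeter} proved the uniform upper bound for a compact piece of the paraboloid in $\mathbb T^4$.

For a general hypersurface with principal curvatures of both signs, we know of no improvement on $\rho=\frac14$ when $d\geq4$. Such a hypersurface may contain line segments. A Gaussian beam along a segment saturates the exponent $\frac14$, so an improvement has to use the global geometry of the torus.

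\subsection{Short time dispersion on the torus}
A Schr\"odinger wave of frequency $N$ on $\mathbb T^d$ disperses as in $\mathbb R^d$ for times $|t|\leq N^{-1}$. Burq--G\'erard--Tzvetkov \cite{BGT-Strichartz} derived Strichartz inequalities from this fact. Nakamura \cite{Nakamura} combined it with the duality principle of Frank--Sabin \cite{FS} to obtain sharp Strichartz inequalities for orthonormal systems on $\mathbb T^d$. His method is to pass to a weighted $TT^*$ operator, confine time to a window of length $N^{-1}$, and estimate the operator from the dispersive bound, splitting it if necessary according to the size of $|t-t'|$.

This applies to eigenfunctions as well. Suppose that the frequencies of $u$ lie in a cap of radius $r$ around $\lambda\omega$, where $|\omega|=1$. With the coordinate along $\omega$ as time, $u$ is an approximate Schr\"odinger wave in the other variables. The window of length $r^{-1}$ becomes a tube of length $\lambda/r$, and the $TT^*$ operator becomes a sum over the lattice points of this tube.

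\subsection{Main results}
For $\lambda\geq1$, let $\mathcal H_\lambda$ be the span of the functions $e(m\cdot x)$ with $m\in\Lambda^*$ and $\lambda^2\leq|m|^2\leq\lambda^2+1$. It contains all eigenfunctions of frequency $\lambda$. Throughout, $\Sigma$ is a compact piece of a smooth embedded hypersurface in $\mathbb T^d$.

\begin{theorem}\label{t:main}
Let $d\geq3$, let $\Lambda$ be any lattice, and suppose that the Gaussian curvature of $\Sigma$ vanishes nowhere. Then for every $\varepsilon>0$,
\[
\|u\|_{L^2(\Sigma)}\leq C_\varepsilon\lambda^\varepsilon\|u\|_{L^2(\mathbb T^d)}
\]
holds for all $\lambda\geq1$ and all $u\in\mathcal H_\lambda$.
\end{theorem}

Thus the critical exponent in \eqref{e:problem} is $0$ for the whole class of curved hypersurfaces considered by Bourgain and Rudnick, in every dimension. This is short of their full conjecture: we do not remove the factor $\lambda^\varepsilon$, and we do not address the lower bound.

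The theorem has the following consequence for the Schr\"odinger flow. Here $P_{\leq N}$ is the projection to frequencies $|m|\leq N$.

\begin{theorem}\label{t:ONS}
Let $d$ and $\Sigma$ be as in Theorem \ref{t:main}, and let $\alpha\in[1,\infty]$. For every $\varepsilon>0$, every $N\geq1$ and every orthonormal system $(f_j)_j$ in $L^2(\mathbb T^d)$,
\[
\bigg\|\sum_j\nu_j|e^{it\Delta}P_{\leq N}f_j|^2\bigg\|_{L^1([0,1]\times\Sigma)}\leq C_\varepsilon N^{d(1-\frac1\alpha)+\varepsilon}\|\nu\|_{\ell^\alpha}.
\]
The power of $N$ is sharp up to $\varepsilon$.
\end{theorem}

Without curvature, a part of the argument survives and still improves the exponent $\frac14$.

\begin{theorem}\label{t:general}
Let $d\geq3$ and let $\Sigma$ be arbitrary. Then \eqref{e:problem} holds for all $u\in\mathcal H_\lambda$ whenever $\rho>\frac16$.
\end{theorem}

We describe the proof of Theorem \ref{t:main}. Each lattice point of the tube represents a flight between two nearly tangential encounters with translates of $\Sigma$. Let $q$ be the size of the normal curvature of $\Sigma$ in the direction $\omega$. If $q\sim1$, the dispersive estimate controls the sum over all flights. On a saddle $q$ can be arbitrarily small, and then it controls only the short flights.

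For long flights we use that a nearly asymptotic direction is defocused strongly on reflection. A broken ray is therefore essentially determined by its ends and by the translates of $\Sigma$ that it visits. By counting broken rays, we show that the long flights are harmless once boundedly many smaller caps are discarded at each point of phase space. The discarded caps are handled by induction on $r$.

Discarding boundedly many caps and inducting on scales is an idea of Bourgain--Guth \cite{BG} and Guth \cite{Guth}. The rigidity of broken rays with a given itinerary is familiar from scattering by convex obstacles, see Ikawa \cite{Ikawa}. We use no result from these three papers, and no number theory.

Section 2 contains the duality principle and two standard tools. We prove Theorem \ref{t:main} in Section 3, Theorem \ref{t:ONS} in Section 4 and Theorem \ref{t:general} in Section 5.

\section{Preliminaries}

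Put $n=d-1$, and write $\|u\|^2=\sum|a_m|^2$. We fix an integer $J\geq10$, assume that $\lambda$ is large in terms of $J$, and set
\[
K=\lambda^{1/J^2}.
\]
Constants in $\lesssim$ and $O(\cdot)$ may depend on $\Sigma$, $\Lambda$ and $J$. An exponent denoted by $C$ depends only on $d$, and $A\lessapprox B$ means $A\lesssim K^CB$. A quantity is \emph{negligible} if it is $O_B(\lambda^{-B})$ for every $B$. We also use a small constant $\delta>0$ depending only on $\Sigma$ and $\Lambda$. Constants in $O(\delta)$ do not depend on $\delta$ or $J$.

Our form of the duality principle is the following.

\begin{lemma}\label{l:duality}
Let $\alpha_c$ be finitely many Fourier transforms of compactly supported measures on $\mathbb R^d$. Let $M\geq0$ be a Schwartz function with $M\geq1$ on a set $\Omega\subset\Lambda^*$. Define matrices $G_k$ by
\[
G_k(c,c')=\int_{\mathbb R^d}M(m)e(k\cdot m)\alpha_c(m)\overline{\alpha_{c'}(m)}\,\mathrm dm.
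\]
Then
\[
\sum_c\Big|\sum_{m\in\Omega}a_m\alpha_c(m)\Big|^2\lesssim\Big\|\sum_{k\in\Lambda}G_k\Big\|\sum_{m\in\Omega}|a_m|^2.
\]
\end{lemma}

\begin{proof}
The best constant is the norm of the matrix $\sum_{m\in\Omega}\alpha_c(m)\overline{\alpha_{c'}(m)}$. As a quadratic form this is at most $\sum_{m\in\Lambda^*}M(m)\alpha_c(m)\overline{\alpha_{c'}(m)}$. Now apply the Poisson summation formula.
\end{proof}

\begin{lemma}[H\"ormander \cite{Hormander-osc}]\label{l:Hormander}
Let $B\subset\mathbb R^p$ be a fixed ball. Let $\phi$ be a real function on $2B\times2B$ with bounded derivatives and $\|\partial_y\partial_{y'}\phi-I\|\leq\frac12$. Then the operator with kernel $e(R\phi(y,y'))$ has norm $O(|R|^{-p/2})$ on $L^2(B)$.
\end{lemma}

\begin{lemma}\label{l:polynomial}
Let $\Phi$ be a real function with bounded derivatives on an interval of length $O(1)$, and let $B,B'\geq\lambda^{-2}$.
\begin{enumerate}
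\item The set $\{|\Phi|\leq B\}$ is covered by $O(K^4)$ intervals on which $|\Phi|\lesssim B$.
\item A family of disjoint intervals, on each of which $|\Phi|\leq B$ and $\operatorname{osc}\Phi\geq B'$, has $O(K^4(1+B/B'))$ members.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut the domain into intervals of length $K^{-4}$. On each of them, $\Phi$ is within $O(\lambda^{-4})$ of a polynomial $\mathcal P$ of degree less than $J^2$. The set $\{|\mathcal P|\leq2B\}$ consists of $O(1)$ intervals, and the total variation of $\mathcal P$ on it is $O(B)$. Both claims follow.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

\subsection{Reduction to one step}
Choose a smooth cutoff $\beta$ on the hypersurface, equal to $1$ on $\Sigma$ and supported where the curvature does not vanish. Put $\mathrm d\sigma=\beta^2\mathrm dS$. Let $\mathcal N(r)$ be the supremum of $\int|u|^2\,\mathrm d\sigma$ over all $u\in\mathcal H_\lambda$ with $\|u\|=1$ whose frequencies lie in some ball $B(\lambda\omega,r)$, $|\omega|=1$.

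\begin{proposition}\label{p:step}
If $K^{16}\leq r\leq\lambda/K$, then $\mathcal N(r)\lesssim\mathcal N(rK^{-1/2})+\lambda^{C/J}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:main}]
By the Cauchy--Schwarz inequality, $\mathcal N(K^{16})\lessapprox1$ and $\int|u|^2\,\mathrm d\sigma\lessapprox\mathcal N(\lambda/K)\|u\|^2$ for every $u\in\mathcal H_\lambda$. At most $2J^2$ applications of Proposition \ref{p:step} give $\mathcal N(\lambda/K)\lesssim\lambda^{C/J}$. Since $C$ does not depend on $J$, it remains to take $J$ large.
\end{proof}

We turn to Proposition \ref{p:step}. Fix $r,\omega,u$ as in the definition of $\mathcal N(r)$, and put $\tau=r^2/\lambda$. Write $m=(m_1,\xi)\in\mathbb R\times\mathbb R^n$ with $m_1=m\cdot\omega$. The frequencies of $u$ satisfy
\[
|\xi|\leq r,\qquad m_1-\lambda=p(\xi)+O(\lambda^{-1}),\qquad p(\xi)=\sqrt{\lambda^2-|\xi|^2}-\lambda.
\]
Tile the $\xi$-space by cubes $\theta$ of side $r/K$ and write $u=\sum_\theta u_\theta$ accordingly. There are $O(K^n)$ terms, and
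\begin{equation}\label{e:narrow}
\sum_\theta\int|u_\theta|^2\,\mathrm d\sigma\leq\mathcal N(rK^{-1/2}).
\end{equation}

Write $\beta^2=\sum_i\beta_i^2$, with $O(1)$ smooth functions $\beta_i$ supported in patches of diameter at most $\delta$. It suffices to treat one patch. Let $\nu$ be the unit normal.

Suppose first that $|\nu\cdot\omega|\geq\delta$ on the patch. If $m,\tilde m$ come from non-adjacent cubes, then $|m-\tilde m|\geq r/K$ and $|(m-\tilde m)\cdot\omega|\lesssim K^{-1}|m-\tilde m|$. So the component of $m-\tilde m$ tangent to the patch is $\gtrsim r/K$, and the corresponding cross term is negligible. The remaining terms are bounded by \eqref{e:narrow}.

Otherwise, choose orthonormal coordinates $(t,z)\in\mathbb R\times\mathbb R^n$, with $t$ along $\omega$, in which the patch is a graph
\[
z=Z(x)=(y,F(x)),\qquad x=(t,y)\in\mathbb R\times\mathbb R^{n-1},\quad|x|=O(\delta),
\]
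with $|\nabla F|=O(\delta)$. Outside a large multiple of this ball we extend $F$ to $\mathbb R^n$, keeping the gradient small and all derivatives bounded. Rotating the $y$ variables, we may assume that $\nabla_yF_t(0)=(A,0,\dots,0)$ with $A\geq0$. Since $D^2F(0)$ is uniformly invertible,
\begin{equation}\label{e:curvature}
|F_{tt}(0)|+A\geq2a_0
\end{equation}
for some $a_0>0$ depending only on $\Sigma$. The integral over the patch equals $\|Vu\|_{L^2(\mathbb R^n)}^2$, where
\[
Vu(x)=b(x)e(-\lambda t)u(t,Z(x))
\]
and $b$ is a smooth cutoff. We write $\xi=(\xi',\xi_n)$ to match $z=(y,F)$.

\subsection{Decomposition into cells}
Define
\[
L(x)=\max\Big\{K^4,\ \max_{2\leq j\leq J^2}|r\partial_t^jF(x)|^{1/j}\Big\},
\]
so that $K^4\leq L(x)\lesssim r^{1/2}$. By Taylor's formula and $K^{4J^2}=\lambda^4$, we have $L(\tilde x)\sim L(x)$ if $|\tilde t-t|$ and $|\tilde y-y|$ are at most small multiples of $L(x)^{-1}$ and $L(x)/r$ respectively.

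Hence we may use the partition of unity for a slowly varying metric \cite[Theorem 1.4.10]{Hormander-book}. It gives boundedly overlapping boxes $P$, with centres $x_P=(t_P,y_P)$ and dimensions comparable to
\[
L_P^{-1}\times(L_P/r)\times\dots\times(L_P/r),\qquad L_P=L(x_P),
\]
and bump functions $\chi_P$ adapted to them with $\sum_P\chi_P^2=1$. We keep only the boxes that meet the support of $b$.

A \emph{cell} is a pair $c=(P,\eta)$, where $\eta=(\eta_1,\eta')$ belongs to the frequency lattice for Fourier series on $P$. Put $\varphi_c=|P|^{-1/2}\chi_P\,e(\eta\cdot x)$. By Parseval's identity,
\begin{equation}\label{e:frame}
\sum_c|\langle g,\varphi_c\rangle|^2\leq\|g\|_{L^2}^2,
\end{equation}
with equality for $g=Vu$.

Let $\alpha_c(m)=\langle V[e(m\,\cdot)],\varphi_c\rangle$ for $m\in\mathbb R^d$. After $P$ is rescaled to a unit cube, all derivatives of $rF$ of order at least two are bounded. For pure $t$-derivatives this is the definition of $L$, and for the others it follows from $1\leq L_P\lesssim r^{1/2}$. Integration by parts therefore gives, for $|\xi|\lesssim r$ and every $B$,
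\begin{equation}\label{e:decay}
|\alpha_c(m)|\lesssim_B|P|^{\frac12}\Big(1+\frac{|m_1-\lambda+\xi_nF_t(x_P)-\eta_1|}{L_P}+\frac{|\xi'+\xi_n\nabla_yF(x_P)-\eta'|}{r/L_P}\Big)^{-B}.
\end{equation}

\begin{proposition}\label{p:exceptional}
To each cell $c$ one can assign a set $\mathcal E(c)$ of $O(1)$ cubes such that
\begin{equation}\label{e:light}
\sum_\theta\sum_{c:\ \theta\notin\mathcal E(c)}|\langle Vu_\theta,\varphi_c\rangle|^2\lesssim\lambda^{C/J}.
\end{equation}
\end{proposition}

This implies Proposition \ref{p:step}. Indeed,
\[
|\langle Vu,\varphi_c\rangle|^2\lesssim\sum_{\theta\in\mathcal E(c)}|\langle Vu_\theta,\varphi_c\rangle|^2+K^n\sum_{\theta\notin\mathcal E(c)}|\langle Vu_\theta,\varphi_c\rangle|^2,
\]
and we sum over $c$ using \eqref{e:frame}, \eqref{e:narrow} and \eqref{e:light}. The rest of the section is the proof of Proposition \ref{p:exceptional}.

\subsection{Boxes that are not glancing}
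Call $P$ \emph{glancing} if
\[
L_P>K^{-4}\tau\qquad\text{and}\qquad|F_t(x_P)|<K^5L_P/r.
\]
Let $c=(P,\eta)$ with $P$ not glancing. Let $\mathcal E(c)$ consist of the cubes containing a frequency of $u$ for which the bracket in \eqref{e:decay} is at most $K$. The contribution of these cells to \eqref{e:light} is negligible, so we only need to check that $\#\mathcal E(c)\lesssim1$.

Put $\xi(a)=(\eta'-a\nabla_yF(x_P),a)$ and $\Psi(a)=p(\xi(a))+aF_t(x_P)$. A frequency as above satisfies
\[
|\xi-\xi(\xi_n)|\leq rK^{-3},\qquad|\Psi(\xi_n)-\eta_1|\lesssim KL_P+K\tau/L_P.
\]
On the relevant range, $-\Psi''\gtrsim\lambda^{-1}$ and $\Psi'=F_t(x_P)+O(r/\lambda)$.

If $L_P\leq K^{-4}\tau$, then $|\Psi(\xi_n)-\eta_1|\lesssim K^{-3}\tau$. This confines $\xi_n$ to two intervals of length $O(rK^{-3/2})$. In the remaining case we have $|F_t(x_P)|\geq K^5L_P/r\geq Kr/\lambda$ and $|\Psi(\xi_n)-\eta_1|\lesssim KL_P$. This confines $\xi_n$ to one interval of length $O(rK^{-4})$. In both cases $\#\mathcal E(c)\lesssim1$.

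\subsection{The Gram matrix of the glancing cells}
At the cost of a factor $\log\lambda$ in \eqref{e:light}, we fix $L\geq K^4$ and from now on consider only glancing boxes with $L\leq L_P<2L$. We assume that there is at least one. Put
\[
\ell=L^{-1},\qquad\kappa=L/r,\qquad q=L^2/r=\kappa/\ell.
\]
The boxes have length $\sim\ell$ in $t$ and $\sim\kappa$ in $y$. We have
\begin{equation}\label{e:parameters}
q\lesssim1,\qquad\kappa\lesssim K^{-8},\qquad\tau\lesssim K^4L,\qquad r^3\lesssim K^8\lambda^2.
\end{equation}
By Taylor's formula, for $|t-t_P|\lesssim\ell$ and $|y-y_P|\lesssim\kappa$,
\begin{equation}\label{e:box}
|F_t(x)|\lesssim K^5\kappa,\qquad|F_{tt}(x)|\lesssim q,\qquad|Z(x)-Z(x_P)|\lesssim K^5\kappa.
\end{equation}
Cells with $|\eta_1|>K^6L$ or $|\eta'|>Kr$ contribute negligibly by \eqref{e:decay}. We set $\mathcal E(c)=\emptyset$ for them and discard them. At most $\lambda^C$ cells remain, so negligible matrix entries can be ignored.

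The short time window is
\[
T=K^{-9}\lambda/r\geq1.
\]
By \eqref{e:parameters}, the frequencies of $u$ satisfy
\[
\Big|m_1-\lambda+\frac{|\xi|^2}{2\lambda}\Big|\lesssim\frac{r^4}{\lambda^3}+\frac1\lambda\lesssim\frac1{KT}.
\]
Take an even real $\chi\in C_c^\infty(-1,1)$ with $\widehat\chi\geq0$ and $\widehat\chi\geq1$ near $0$. Take a bump function $\psi_\theta\geq0$ equal to $1$ on $\theta$ and supported in $2\theta$. We apply Lemma \ref{l:duality} to $u_\theta$ with
\[
M(m)=\widehat\chi\Big(T\Big(m_1-\lambda+\frac{|\xi|^2}{2\lambda}\Big)\Big)\psi_\theta(\xi),
\]
and denote the resulting matrices by $G_k^\theta$. Note that $G^\theta_{-k}=(G^\theta_k)^*$ and $G_0^\theta\geq0$. Writing $k=(k_1,\bar k)$, we have $G_k^\theta(c,c')=e(\lambda k_1)\langle\mathcal T_k\varphi_{c'},\varphi_c\rangle$, where $\mathcal T_k$ has kernel
\[
\frac{b(x)b(\tilde x)}T\,\chi\Big(\frac hT\Big)\,S\big(h,Z(x)-Z(\tilde x)+\bar k\big),\qquad h=t-\tilde t+k_1,
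\]
and
\[
S(h,z)=\int e\Big(z\cdot\xi-\frac{h|\xi|^2}{2\lambda}\Big)\psi_\theta(\xi)\,\mathrm d\xi.
\]
Only $|k_1|\leq2T$ occurs. Put $s_k=|k_1|r/\lambda\leq2K^{-9}$.

We say that $c=(P,\eta)$ and $\tilde c=(\tilde P,\tilde\eta)$ are \emph{linked through $k$ and $\xi$} if
\begin{gather}
|\xi'+\xi_n\nabla_yF(x_P)-\eta'|\leq K^2r\ell,\qquad|\xi'+\xi_n\nabla_yF(x_{\tilde P})-\tilde\eta'|\leq K^2r\ell,\label{e:link1}\\
|Z(x_P)-Z(x_{\tilde P})+\bar k-k_1\xi/\lambda|\leq K^6(\kappa+s_k\ell).\label{e:link2}
\end{gather}
Exchanging the two cells replaces $k$ by $-k$.

\begin{lemma}\label{l:link}
The sum of $|G_k^\theta(c,\tilde c)|$, over those $k$ for which $c,\tilde c$ are not linked through $k$ and some $\xi\in2\theta$, is negligible.
\end{lemma}

\begin{proof}
Split $\psi_\theta$ smoothly into pieces at scale $r\ell=\kappa^{-1}$, and let $\xi$ be a point of the support of one piece. Its contribution to $S(h,z)$ is
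\[
O_B\bigg((r\ell)^n\Big(1+\frac{|z-h\xi/\lambda|}{\kappa+|h|r\ell/\lambda}\Big)^{-B}\bigg).
\]
We have $|h-k_1|r/\lambda\lesssim\tau/r\lesssim K^4\kappa$. Together with \eqref{e:box}, this shows that the contribution is negligible, and rapidly decreasing in $\bar k$, when \eqref{e:link2} fails. When \eqref{e:link1} fails, it is negligible by \eqref{e:decay}.
\end{proof}

By \eqref{e:link2} and \eqref{e:parameters} we may assume $|\bar k|=O(\delta)$. As $\delta$ is small, every such $k\neq0$ has $|k_1|\gtrsim1$ and $|h|\sim|k_1|$. The number of such $k\neq0$ with $|k_1|\leq H$ is $O(H)$.

The next lemma contains the dispersive estimates.

\begin{lemma}\label{l:block}
Let $k\neq0$. Consider a block of $G_k^\theta$ whose rows come from boxes lying over one $t$-interval of length $\ell_0$, and likewise for its columns.
\begin{enumerate}
\item The norm of the block is $\lesssim\ell_0T^{-1}(\lambda/|k_1|)^{1/2}$.
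\item If $A\geq a_0$ and $\ell_0\lesssim\ell$, then the norm is $\lessapprox|k_1|^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:frame} it suffices to bound $\mathcal T_k$ between the two unions of boxes. We have
\[
S(h,z)=(ih/\lambda)^{-n/2}\int\check\psi_\theta(v)\,e\Big(\frac{\lambda|z-v|^2}{2h}\Big)\,\mathrm dv,\qquad\|\check\psi_\theta\|_{L^1}\lesssim1.
\]
Fix $t,\tilde t,v$. Up to unimodular functions of $y$ and of $\tilde y$, the exponential is $e(-\lambda h^{-1}Z(x)\cdot Z(\tilde x))$. The mixed Hessian of $Z(x)\cdot Z(\tilde x)$ in $(y,\tilde y)$ is $I+O(\delta)$. By Lemma \ref{l:Hormander} in $n-1$ variables, the operator for fixed $t,\tilde t$ has norm $\lesssim T^{-1}(\lambda/|k_1|)^{1/2}$. Integration in $t,\tilde t$ gives (1).

For (2), write $y=(y_1,w)$ with $w\in\mathbb R^{n-2}$, and use $(t,F_t,w)$ as coordinates. When $t$ and $F_t$ are fixed, $\partial_wy_1=O(\delta)$. So Lemma \ref{l:Hormander} applies in the $n-2$ variables $w$, and gives the bound $T^{-1}\lambda/|k_1|$. By \eqref{e:box}, $(t,F_t)$ ranges over a set of area $O(K^5\kappa\ell)$. Since $\kappa\ell=1/r$, the norm is $\lesssim K^{14}/|k_1|$.
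\end{proof}

\subsection{Short flights}
We first count the boxes near a transversal line.

\begin{lemma}\label{l:multiplicity}
Let $D\geq1$ and $\mathcal L=\{(y_0-a\mathbf v,a):a\in\mathbb R\}\subset\mathbb R^n$ with $|\mathbf v|=O(\delta)$. The number of boxes $P$ with $\operatorname{dist}(Z(x_P),\mathcal L)\leq D\kappa$ is $\lessapprox D^n$.
\end{lemma}

\begin{proof}
Let $y(t)$ solve $y+\mathbf vF(t,y)=y_0$, and put $\Phi(t)=F_t(t,y(t))$. Both functions have bounded derivatives, and $|y'|\lesssim|\Phi|$. Let $P$ be one of the boxes, and $I_P=[t_P-\ell,t_P+\ell]$. For $t\in I_P$, \eqref{e:box} gives
\begin{equation}\label{e:curve}
|y(t)-y_P|\lesssim|y_P+\mathbf vF(t,y_P)-y_0|\lesssim K^5D\kappa,\qquad|\Phi(t)|\lesssim K^5D\kappa.
\end{equation}
Hence each $I_P$ meets $I_{\tilde P}$ for $\lessapprox D^{n-1}$ of the boxes $\tilde P$. It remains to show that a disjoint family of intervals $I_P$ has $\lessapprox D$ members.

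This is trivial if $L\leq K^6D$. Otherwise $r|\partial_t^jF(x_P)|=L_P^j$ for some $2\leq j\leq J^2$. Taylor's formula and the equivalence of norms on polynomials of bounded degree show that the oscillation of $F_t(\cdot,y_P)$ on $I_P$ is $\gtrsim\kappa$. By \eqref{e:curve} and $|y'|\lesssim|\Phi|$, the derivative of $\Phi-F_t(\cdot,y_P)$ is $O(K^5D\kappa)$ on $I_P$. Its oscillation there is thus $O(\kappa/K)$, and $\operatorname{osc}_{I_P}\Phi\gtrsim\kappa$. Now use Lemma \ref{l:polynomial}(2).
\end{proof}

Put $\Theta=K^{2J}=\lambda^{2/J}$. We call $k\neq0$ \emph{short} if $s_k<\Theta q$, and \emph{long} otherwise.

\begin{lemma}\label{l:short}
We have $\|G_0^\theta\|\lessapprox1$ and $\sum_{k\ \mathrm{short}}\|G_k^\theta\|\lessapprox\Theta^{n+1/2}$.
\end{lemma}

\begin{proof}
For two cells over the same box, \eqref{e:decay} and \eqref{e:parameters} give
\[
|G_0^\theta(c,\tilde c)|\lesssim T^{-1}|P|\,r(r\ell)^{n-1}\sim K^9\tau\ell\lessapprox1.
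\]
By \eqref{e:link1}, each cell is linked to $\lessapprox1$ cells over the same box. So each diagonal block of $G_0^\theta$, corresponding to one box, has norm $\lessapprox1$. By positivity the same holds for the blocks between two boxes. By \eqref{e:link2} and Lemma \ref{l:multiplicity}, each box interacts with $\lessapprox1$ boxes. Schur's test gives the first claim.

Let $k$ be short, and put $\varrho=r\ell\max\{1,q/s_k\}$. Then
\[
|k_1|\varrho/\lambda\sim\kappa+s_k\ell\lesssim\Theta\kappa.
\]
Group the cells into bundles, a bundle consisting of the cells with a given box and with $\eta'$ in a given grid cube of side $\varrho$. Fix a bundle over $P$. By \eqref{e:link1}, the frequency $\xi$ of any link from this bundle lies at distance $\lessapprox\varrho$ from a fixed line with direction $(-\nabla_yF(x_P),1)$. By \eqref{e:link2}, $Z(x_{\tilde P})$ lies at distance $\lessapprox\Theta\kappa$ from a fixed parallel line. Lemma \ref{l:multiplicity} leaves $\lessapprox\Theta^n$ choices of $\tilde P$. Given $\tilde P$, \eqref{e:link2} determines $\xi$ up to an error $\lessapprox\varrho$, and then \eqref{e:link1} leaves $\lessapprox1$ bundles over $\tilde P$.

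The same count holds with rows and columns exchanged. By Schur's test and Lemma \ref{l:block}(1),
\[
\|G_k^\theta\|\lessapprox\Theta^n\ell\,T^{-1}(\lambda/|k_1|)^{1/2}.
\]
Summing over $|k_1|<\Theta q\lambda/r$ gives $\lessapprox\Theta^{n+1/2}\ell(qr)^{1/2}=\Theta^{n+1/2}$.
\end{proof}

\subsection{Long flights}
Suppose that long vectors exist. Then $q\leq\Theta^{-1}$, so \eqref{e:box} and \eqref{e:curvature} give $A\geq a_0$. This is the only use of curvature in the paper. Split the long vectors into $O(1)$ groups
\[
H\leq|k_1|<KH,\qquad\text{where}\quad s:=Hr/\lambda\in[\Theta q,1].
\]
Fix one group. It contains $O(KH)$ vectors.

Write $y=(y_1,w)$, and let $y_1=g(t,w)$ be the solution of $F_t=0$. Define
\[
\mathbf Z(t,w)=Z(t,g(t,w),w),\qquad\mathbf N(t,w)=\nabla_yF(t,g(t,w),w).
\]
Since $\partial_tg=-F_{tt}/F_{ty_1}$ and $F_t=0$ at these points,
\begin{equation}\label{e:contour}
\begin{aligned}
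&|\partial_t\mathbf Z|\lesssim|\partial_tg|,&&\partial_w\mathbf Z=(0,I,0)^{\mathsf T}+O(\delta),\\
&\mathbf N=O(\delta),&&\partial_t\mathbf N=(A,0)+O(\delta)+O(|\partial_tg|).
\end{aligned}
\end{equation}

A \emph{cluster} is the non-empty set of all cells for which $t_P$, $w_P$ and $\eta'$ lie in given grid cubes of sides $\ell$, $s\ell$ and $r\ell$ respectively. For each cluster $\gamma$, let $t_\gamma,w_\gamma,\eta'_\gamma$ be the data of one of its cells. Let $\mathbf Z_\gamma,\mathbf N_\gamma$ be the values of $\mathbf Z,\mathbf N$ at $(t_\gamma,w_\gamma)$.

For any cell of $\gamma$, \eqref{e:box} gives $|y_{P,1}-g(t_\gamma,w_P)|\lesssim K^5\kappa\leq s\ell$. It follows that
\begin{equation}\label{e:cluster}
|Z(x_P)-\mathbf Z_\gamma|\lesssim s\ell,\qquad|\nabla_yF(x_P)-\mathbf N_\gamma|\lesssim\ell,
\end{equation}
and also that
\begin{equation}\label{e:flat}
|\partial_tg(t_\gamma,w_\gamma)|\lesssim K^5q\leq K^{-J}s.
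\end{equation}

Two clusters are linked through $k$ and $\xi$ if they contain cells so linked. A \emph{chain} is a sequence $(\gamma_0,k^1,\gamma_1,\dots,k^J,\gamma_J)$, with each $k^j$ in our group, for which there are $\xi^1,\dots,\xi^J$ of size $O(r)$ such that $\gamma_{j-1}$ and $\gamma_j$ are linked through $k^j$ and $\xi^j$, and
\[
|\xi^{j+1}-\xi^j|\geq r/K\qquad(1\leq j<J).
\]
The following count is the main point of the proof. Its content is that each step of a chain offers essentially no freedom beyond the choice of $k^j$.

\begin{lemma}\label{l:chains}
The number of chains is $O(\lambda^{C_1}H^J)$, where $C_1$ depends only on $d$.
\end{lemma}

\begin{proof}
For each chain fix a choice of the $\xi^j$. Put $v_j=\xi^j/r$ and $s_j=k_1^jr/\lambda$, so that $s\leq|s_j|\leq Ks$. We abbreviate the index $\gamma_j$ to $j$. By \eqref{e:link1}, \eqref{e:link2} and \eqref{e:cluster},
\begin{align}
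\mathbf Z_{j-1}-\mathbf Z_j+\bar k^j&=s_jv_j+O(K^7s\ell),\label{e:flight}\\
v_i'+v_{i,n}\mathbf N_j&=\eta_j'/r+O(K^2\ell)\qquad(i=j,\,j+1).\label{e:tangential}
\end{align}
With $a_j=v_{j+1,n}-v_{j,n}$, the second relation gives the reflection law
\begin{equation}\label{e:reflection}
(v_{j+1}-v_j)'+a_j\mathbf N_j=O(K^2\ell)\qquad(1\leq j<J).
\end{equation}
Since $K^2\ell\leq K^{-2}$ and $|v_{j+1}-v_j|\geq K^{-1}$, we have $K^{-1}\lesssim|a_j|\lesssim1$.

\emph{Step 1: coarse data.} Tile the $w$-space by cubes $Q$ of side $K^{-J}s$, and apply Lemma \ref{l:polynomial}(1) to $\partial_tg$ at the centre of $Q$. In view of \eqref{e:flat}, we obtain $O(K^4)$ intervals $I$ with two properties. The sets $I\times Q$ contain all points $(t_\gamma,w_\gamma)$ with $w_\gamma\in Q$, and
\begin{equation}\label{e:label}
|\partial_tg|\lesssim K^{-J}s\quad\text{on }I\times Q.
\end{equation}
Label each cluster by one set $I\times Q$ containing its point.

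Now fix $\gamma_0,\gamma_1,\gamma_J$, the vectors $k^j$, and the labels of all the $\gamma_j$. There are at most $\lambda^C$ choices for the three clusters and $O((KH)^J)$ choices for the vectors. By \eqref{e:flight}, $w_{j-1}$ and $k^j$ determine $w_j$ up to an error $\lessapprox s$. So each label can be chosen in $O(K^{CJ})$ ways, given the previous one. As $K^{J^2}=\lambda$, the total number of choices is $O(\lambda^CH^J)$.

\emph{Step 2: rigidity.} Take two chains with the same coarse data, and use a dot for the difference between corresponding quantities. Put
\[
E=\max_j|\dot t_j|,\qquad D_j=|\dot w_j|/s,\qquad R_j=K^7\ell+K^{-J}E+D_{j-1}+D_j.
\]
The labels are convex, so \eqref{e:contour} and \eqref{e:label} give
\begin{align*}
\dot{\mathbf Z}_j&=(0,\dot w_j,0)+O(\delta)|\dot w_j|+O(K^{-J}sE),\\
\dot{\mathbf N}_j&=(A\dot t_j,0)+O(\delta)|\dot t_j|+O(D_j).
\end{align*}
Let $1\leq j<J$ and $\zeta=-\dot w_{j+1}/s_{j+1}$. From \eqref{e:flight},
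\[
\dot v_j=O(R_j),\qquad\dot v_{j+1}=(0,\zeta,0)+O(\delta)|\zeta|+O(R_j).
\]
Subtract the two instances of \eqref{e:reflection}, and use $\mathbf N=O(\delta)$. With $a_j$ taken from the first chain, we obtain
\[
(Aa_j\dot t_j,\zeta)=O(\delta)\big(|a_j\dot t_j|+|\zeta|\big)+O(R_j).
\]
Since $A\geq a_0$ and $\delta$ is small, $|a_j\dot t_j|+|\zeta|\lesssim R_j$. Therefore
\[
|\dot t_j|+D_{j+1}\lesssim KR_j\qquad(1\leq j<J).
\]
As $D_0=D_1=0$, induction on $j$ gives
\[
|\dot t_j|+D_{j+1}\lesssim K^j(K^7\ell+K^{-J}E).
\]
Also $\dot t_0=\dot t_J=0$. Hence $E\lesssim K^{J+6}\ell+K^{-1}E$, and the last term can be absorbed for large $\lambda$.

We conclude that all the quantities $|\dot t_j|$, $D_j$, $|\dot v_j|$ and $|\dot{\mathbf N}_j|$ are $O(K^{J+7}\ell)$. By \eqref{e:tangential}, so is $|\dot\eta_j'|/r$. Given one chain, this leaves $O(K^{CJ})$ possibilities for each cluster of the other. Thus there are $O(K^{CJ^2})=O(\lambda^C)$ chains with the same coarse data.
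\end{proof}

We now choose the exceptional cubes. For a set $\mathcal S$ of clusters, let $\deg_\theta(\gamma,\mathcal S)$ be the number of pairs $(k,\tilde\gamma)$, with $k$ in our group and $\tilde\gamma\in\mathcal S$, such that $\gamma,\tilde\gamma$ are linked through $k$ and some $\xi\in2\theta$. Put $\mu=\lambda^{(C_1+1)/J}$, and call $\theta$ \emph{heavy} for $(\gamma,\mathcal S)$ if
\[
\deg_\theta(\gamma,\mathcal S)>\mu H.
\]
Let $C_0=C_0(d)$ bound the number of cubes $\tilde\theta$ with $\operatorname{dist}(2\theta,2\tilde\theta)<r/K$ for a given $\theta$. Let $\mathcal S_0$ be the set of all clusters, and define
\[
\mathcal S_{j+1}=\{\gamma\in\mathcal S_j:\ \text{more than $C_0$ cubes are heavy for $(\gamma,\mathcal S_j)$}\}.
\]

\begin{lemma}\label{l:empty}
The set $\mathcal S_J$ is empty.
\end{lemma}

\begin{proof}
Suppose that $\gamma_0\in\mathcal S_J$. Choose a cube $\theta_1$ heavy for $(\gamma_0,\mathcal S_{J-1})$. It provides more than $\mu H$ pairs $(k^1,\gamma_1)$ with $\gamma_1\in\mathcal S_{J-1}$. For each of them, some cube $\theta_2$ heavy for $(\gamma_1,\mathcal S_{J-2})$ satisfies $\operatorname{dist}(2\theta_1,2\theta_2)\geq r/K$. It provides more than $\mu H$ pairs $(k^2,\gamma_2)$. After $J$ steps we have more than $(\mu H)^J=\lambda^{C_1+1}H^J$ distinct chains. For large $\lambda$ this contradicts Lemma \ref{l:chains}.
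\end{proof}

\begin{proof}[Completion of the proof of Proposition \ref{p:exceptional}]
Let $c$ be one of the remaining cells. For each group of long vectors, the cluster $\gamma$ containing $c$ lies in $\mathcal S_j\setminus\mathcal S_{j+1}$ for exactly one $j<J$, by Lemma \ref{l:empty}. We call $j$ the level of $c$ for this group. At most $C_0$ cubes are heavy for $(\gamma,\mathcal S_j)$. Let $\mathcal E(c)$ be the union of these cubes over all groups. Then $\#\mathcal E(c)\lesssim1$.

Fix $\theta$, and sort the cells with $\theta\notin\mathcal E(c)$ into $O(1)$ classes according to their levels for all the groups. Let $\mathcal A$ be one class, and consider one group, for which $\mathcal A$ has level $j$. Every cluster $\gamma$ meeting $\mathcal A$ lies in $\mathcal S_j$ and satisfies $\deg_\theta(\gamma,\mathcal S_j)\leq\mu H$. By Lemma \ref{l:block}(2), each block of $G_k^\theta$ between two clusters has norm $\lessapprox H^{-1}$. The sum of the $G_k^\theta$ over the group is self-adjoint. By Lemma \ref{l:link} and Schur's test, its restriction to $\mathcal A\times\mathcal A$ has norm $\lessapprox\mu$.

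Adding the groups and using Lemma \ref{l:short}, we find that $\sum_kG_k^\theta$ has norm $O(\lambda^{C/J})$ on $\mathcal A\times\mathcal A$. Lemma \ref{l:duality} now gives
\[
\sum_{c\in\mathcal A}|\langle Vu_\theta,\varphi_c\rangle|^2\lesssim\lambda^{C/J}\|u_\theta\|^2.
\]
Summing over the classes, the cubes $\theta$ and the dyadic values of $L$ proves \eqref{e:light}.
\end{proof}

\section{The trace inequality for orthonormal systems}

\begin{proof}[Proof of Theorem \ref{t:ONS}]
We begin with one function. Write $P_{\leq N}f=\sum_{0\leq i\leq N^2}g_i$, where the frequencies of $g_i$ satisfy $i\leq|m|^2<i+1$. Let $g_{i,l}$ be obtained by multiplying the coefficients of $g_i$ by $(|m|^2-i)^l$. Then $\|g_{i,l}\|\leq\|g_i\|$ and
\[
e^{it\Delta}P_{\leq N}f=\sum_{l\geq0}\frac{(-4\pi^2\sqrt{-1}\,t)^l}{l!}\sum_ie(-2\pi i\,t)\,g_{i,l},
\]
where $i$ in the inner sum is the integer index. The functions $e(-2\pi i\,t)$ are orthogonal on every interval of length $1/(2\pi)$. We apply Theorem \ref{t:main} to $g_{i,l}\in\mathcal H_{\sqrt i}$, the case $i=0$ being trivial, and obtain
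\[
\|e^{it\Delta}P_{\leq N}f\|_{L^2([0,1]\times\Sigma)}^2\leq C_\varepsilon N^\varepsilon\|f\|_{L^2(\mathbb T^d)}^2.
\]

Let $b_j$ denote the left-hand side for $f=f_j$. Then $\sup_jb_j\leq C_\varepsilon N^\varepsilon$. Bessel's inequality, applied at each point of $[0,1]\times\Sigma$, gives $\sum_jb_j\lesssim N^d$. By H\"older's inequality,
\[
\sum_j|\nu_j|b_j\leq\|\nu\|_{\ell^\alpha}\|b\|_{\ell^{\alpha'}}\leq C_\varepsilon N^{d(1-\frac1\alpha)+\varepsilon}\|\nu\|_{\ell^\alpha}.
\]

For sharpness we use the example of \cite{Nakamura}. Take the normalized exponentials with $|m|\leq N$, each with weight $1$. Then the left-hand side in the theorem is $\sim N^d$, while $\|\nu\|_{\ell^\alpha}\sim N^{d/\alpha}$.
\end{proof}

\section{On hypersurfaces without curvature}

\begin{proof}[Proof of Theorem \ref{t:general}]
We follow Section 3 with an arbitrary smooth $\Sigma$, and take $\mathcal E(c)=\emptyset$ for all glancing cells. The treatment of the other cells, Lemma \ref{l:block}(1) and the bound $\|G_0^\theta\|\lessapprox1$ do not use curvature. Applying Lemma \ref{l:block}(1) with $\ell_0\sim1$, and then \eqref{e:parameters}, we get
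\[
\sum_{k\neq0}\|G_k^\theta\|\lesssim\frac1T\sum_{0<|k_1|\leq2T}\Big(\frac\lambda{|k_1|}\Big)^{\frac12}\lesssim\Big(\frac\lambda T\Big)^{\frac12}\lessapprox r^{\frac12}\lessapprox\lambda^{\frac13}.
\]
So Proposition \ref{p:step} holds with $K^C\lambda^{1/3}$ in place of $\lambda^{C/J}$. The same iteration gives $\int_\Sigma|u|^2\,\mathrm dS\lesssim K^C\lambda^{1/3}\|u\|^2$, and we take $J$ large.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.

\bibitem{BR-note} J. Bourgain and Z. Rudnick, \emph{Restriction of toral eigenfunctions to hypersurfaces}, C. R. Math. Acad. Sci. Paris \textbf{347} (2009), 1249--1253.

\bibitem{BR} J. Bourgain and Z. Rudnick, \emph{Restriction of toral eigenfunctions to hypersurfaces and nodal sets}, Geom. Funct. Anal. \textbf{22} (2012), 878--937.

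\bibitem{BGT-Strichartz} N. Burq, P. G\'erard and N. Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. \textbf{126} (2004), 569--605.

\bibitem{BGT-restriction} N. Burq, P. G\'erard and N. Tzvetkov, \emph{Restrictions of the Laplace--Beltrami eigenfunctions to submanifolds}, Duke Math. J. \textbf{138} (2007), 445--486.

\bibitem{Demeter} C. Demeter, \emph{On the Bourgain--Rudnick eigenfunction restriction conjecture in four dimensions}, arXiv:2611.29806.

\bibitem{FS} R. L. Frank and J. Sabin, \emph{Restriction theorems for orthonormal functions, Strichartz inequalities, and uniform Sobolev estimates}, Amer. J. Math. \textbf{139} (2017), 1649--1691.

\bibitem{Guth} L. Guth, \emph{Restriction estimates using polynomial partitioning II}, Acta Math. \textbf{221} (2018), 81--142.

\bibitem{HR} H. Hezari and G. Rivi\`ere, \emph{Equidistribution of toral eigenfunctions along hypersurfaces}, arXiv:1801.07858.

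\bibitem{Hormander-osc} L. H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. \textbf{11} (1973), 1--11.

\bibitem{Hormander-book} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem{Hu} R. Hu, \emph{$L^p$ norm estimates of eigenfunctions restricted to submanifolds}, Forum Math. \textbf{21} (2009), 1021--1052.

\bibitem{HZ} X. Huang and C. Zhang, \emph{Restriction of toral eigenfunctions to totally geodesic submanifolds}, Anal. PDE \textbf{14} (2021), 861--880.

\bibitem{Ikawa} M. Ikawa, \emph{Decay of solutions of the wave equation in the exterior of several convex bodies}, Ann. Inst. Fourier \textbf{38} (1988), 113--146.

\bibitem{Nakamura} S. Nakamura, \emph{The orthonormal Strichartz inequality on torus}, Trans. Amer. Math. Soc. \textbf{373} (2020), 1455--1476.

\bibitem{Tataru} D. Tataru, \emph{On the regularity of boundary traces for the wave equation}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{26} (1998), 185--206.

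\bibitem{ZZ} C. Zhang and Z. Zhu, \emph{Restriction estimates for toral eigenfunctions and lattice points in spherical regions}, arXiv:2606.08650.

\end{thebibliography}

\end{document}
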